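\documentclass[final]{siamltex}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Cell}{\mathcal{C}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{Overhanging internal solitary waves in a two-fluid system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study steady gravity waves at the interface between two ideal fluids, for the full Euler equations without vorticity or surface tension. Shallow water models describe the interface as a graph, whereas computations have indicated since 1983 that it can fold over. We prove that it does. For every density ratio, and in every channel whose lower layer is thin enough, there is a connected family of solitary waves that starts from rest and contains overhanging waves. The chord-arc constant of the interface takes arbitrarily small values on this family. The same holds for periodic waves between two deep fluids. We also bound the amplitude of all solitary waves of elevation independently of the upper depth, so that the largest waves of the strongly nonlinear shallow water model have no exact counterpart. The main tool is a regularity estimate for interfaces that need not be graphs.
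\end{abstract}

\begin{keywords}
Internal waves, solitary waves, overhanging waves, rigid lid, two-phase free boundary problems.
\end{keywords}

\begin{AMS}
76B55, 76B25, 35R35, 35Q31.
\end{AMS}

\section{Introduction}
\subsection{General settings}

We consider two layers of ideal fluid, the lighter one on top, and ask what becomes of the waves on their interface as they grow.

Large internal solitary waves are common in the ocean \cite{HM}, and they are mostly studied through asymptotic models. Bona, Lannes and Saut \cite{BLS} for a rigid lid, and Duch\^ene \cite{D} for a free surface, proved that the Euler equations are consistent with a hierarchy of such models. The strongly nonlinear ones put no restriction on the amplitude, but all of them take the interface to be a graph. In the model of Miyata \cite{Mi} and Choi and Camassa \cite{CC}, solitary waves exist up to a maximal amplitude, at which they broaden into a bore. It is natural to ask whether exact waves behave in this way, and whether they remain graphs.

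Computations suggest that they need not. Holyer \cite{Ho} followed periodic waves up to a vertical tangent, and Meiron and Saffman \cite{MS} found overhanging ones. Overhanging solitary waves were computed by Pullin and Grimshaw \cite{PG} and by Rus\aa s and Grue \cite{RG}. These families appear to end with an interface that touches itself \cite{GP,GVW,GVWD}.

The rigorous theory stops at the vertical tangent. Amick and Turner \cite{AT} constructed a global family of solitary waves, and showed that either bores or vertical tangents arise in the limit. Sun \cite{Su} constructed large periodic waves within the class of graphs. The closest result to ours is due to Chen, Walsh and Wheeler \cite{CWW}, who proved that a vertical tangent does develop in the limit along their family of bores of elevation. Steady waves that actually overhang have been obtained with the help of surface tension \cite{CEG} or vorticity \cite{HW,DPMW}. To our knowledge, none was known for irrotational flow under gravity alone.

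We construct such waves, both solitary and periodic, for every density ratio. We follow them beyond the vertical tangent, until two points of the interface are arbitrarily close compared with the length of the arc between them.

The proof uses the angle of the flow, which solves a single divergence form equation across the interface. This equation does not distinguish graphs from other curves. It gives a positive fixed point problem, and it gives an energy inequality from which the velocity is H\"older continuous on each side of any chord-arc interface. It then remains to exclude points where both fluids are at rest relative to the wave.

Several ingredients come from earlier work. Positive operators acting on the angle are classical for one fluid \cite{KN}, as is the passage from periodic to solitary waves \cite{ATo}. The equation for the angle inside a fluid is used in \cite{HN}. We also use the monotonicity formulas of Alt, Caffarelli and Friedman \cite{ACF} and of V\u arv\u aruc\u a and Weiss \cite{VW}. The idea of excluding double stagnation through the decay rate of the velocity appears in \cite{CWW}.

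The rest of this section gives the equations, the results and the equation for the angle. Section~\ref{S2} contains the a priori estimates, and the waves are constructed in Section~\ref{S3}. In Section~\ref{S4} we compare with the shallow water models and say what is left open. The regularity estimate is proved in the Appendix.

\subsection{Notation}
We identify the plane with $\CC$ and write $z=x+iy$. The disc of center $z$ and radius $r$ is $B_r(z)$, and $B_r:=B_r(0)$. We write $X\lesssim Y$ when $X\le CY$ with an absolute constant $C$. A function is \emph{piecewise} $C^{k,\beta}$ if it has this regularity on each side of the interface, up to the interface.

\subsection{The basic equations}
The upper and lower densities are $\rho_1$ and $\rho_2$, and $\gamma:=\rho_1/\rho_2\in(0,1)$. We work in the frame of a wave of speed $c$, and take $c$ as the unit of velocity. There are two configurations.
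\begin{itemize}
\item[(C)] A channel with a flat bottom and a rigid lid. The depths at rest are $h_1$ and $h_2$, the unit of length is $h_2$, and $\delta:=h_1/h_2$. The fluids fill $\{-1<y<\delta\}$.
\item[(D)] Two infinitely deep fluids, which fill the plane. The unit of length is free.
\end{itemize}
The interface is an embedded curve $\Gamma=\{z(s)=x(s)+iy(s):s\in\RR\}$, with
\[ z'(s)=e^{-i\theta(s)},\qquad \theta\in C^{1,\beta}_{\rm loc}\ \text{ for some }\beta>0 .\]
We assume that $y(s)$ is bounded and that $x(s)\to\pm\infty$ as $s\to\pm\infty$. The curve separates the upper fluid $\Omega_1$ from the lower fluid $\Omega_2$. The velocity is $(\psi_y,-\psi_x)$, and $q_j$ denotes its modulus on $\Gamma$ from the side of $\Omega_j$. The steady Euler equations are
\begin{equation}\label{Dir}
\left\{\begin{array}{l}
\Delta\psi=0\ \text{ in }\Omega_1\cup\Omega_2,\qquad \psi=0\ \text{ on }\Gamma,\\
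\psi-y\ \text{ is bounded, and vanishes on the walls in case (C),}
\end{array}\right.
\end{equation}
together with the continuity of the pressure,
\begin{equation}\label{Bern}
q_2^2-\gamma q_1^2=Q(y):=R-2\kappa y\quad\text{on }\Gamma .
\end{equation}
Here $R$ is a constant and $\kappa=(1-\gamma)gh/c^2>0$, where $h$ is the unit of length. In case (D), the two fluids have no relative motion at infinity. In case (C), the speed $c_0$ of linear long waves corresponds to $\kappa=1+\gamma/\delta$.

\begin{definition}
A \emph{wave} is a solution of \eqref{Dir}--\eqref{Bern} with a non-flat interface. It \emph{overhangs} if $x'(s)<0$ for some $s$.

A \emph{solitary wave} is a wave in case (C) such that $y(s),\theta(s)\to0$ as $|s|\to\infty$ and $\nabla\psi\to(0,1)$ as $|x|\to\infty$. Then $R=1-\gamma$. It is a wave \emph{of elevation} if $y\ge0$ on $\Gamma$. It is \emph{monotone} if $\theta$ is odd and $0\le\theta\le\pi$ on $(0,\infty)$.

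A \emph{monotone periodic wave} is a wave for which $\theta$ is odd and $2\ell$-periodic, $0\le\theta\le\pi$ on $(0,\ell)$, and $y(\ell)=0$.
\end{definition}

A monotone wave is thus symmetric, and its height decreases from crest to trough. Nothing is assumed about the sign of $x'$. We set $x(0)=0$ and $L:=x(\ell)$, and in case (D) we choose the unit of length so that $\ell=\pi$. The amplitude and the chord-arc constant are
\[ H:=\sup_\Gamma y,\qquad \mm:=\inf_{s\ne s'}\frac{|z(s)-z(s')|}{|s-s'|}\in[0,1].\]
The number $\mm$ equals $1$ for a flat interface, and it is continuous with respect to uniform convergence of $\theta$.

\subsection{Main results}

\begin{theorem}\label{Tamp}
There is an absolute constant $C_*\ge1$ such that, for all $\gamma\in(0,1)$ and $\delta>0$, every solitary wave of elevation satisfies
\[ H\le H_*:=C_*(1-\gamma)^{-3/2}.\]
\end{theorem}

\begin{theorem}\label{Tsol}
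For every $\gamma\in(0,1)$ there is $m_0>0$ with the following property. Let $\delta\ge8H_*$. There is a set of monotone solitary waves, with smooth interfaces and speeds $c\ge c_0$, such that
\begin{itemize}
\item[(i)] together with the flat interface, it is connected for the uniform convergence of $\theta$;
\item[(ii)] $\mm$ takes on it every value in $(0,1)$;
\item[(iii)] each of its waves with $\mm<m_0$ overhangs.
\end{itemize}
\end{theorem}

\begin{theorem}\label{Tper}
For every $\gamma\in(0,1)$ there are $m_0>0$ and a set of smooth monotone periodic waves in case {\rm(D)} with the properties {\rm(i)--(iii)}. By scaling, overhanging waves of every wavelength exist between two deep fluids.
\end{theorem}

\subsection{Reduction of the equations}
Let $\theta$ be odd and $2\ell$-periodic, with $0\le\theta\le\pi$ on $(0,\ell)$, and suppose that $\mm>0$. Let $\psi$ solve \eqref{Dir}. For the moment we do not assume \eqref{Bern}. If $s_0\in\ell\mathbb Z$, then $z(2s_0-s)$ is the mirror image of $z(s)$ in the vertical line through $z(s_0)$. Therefore
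\begin{equation}\label{axis}
|x(s)-x(s_0)|\ge\mm|s-s_0|\qquad\text{for } s\in\RR,\ s_0\in\ell\mathbb Z .
\end{equation}
In particular $L\ge\mm\ell$, and the arc $\Gamma_0:=z((0,\ell))$ lies in the cell $\Cell$, by which we mean the part of the fluid where $0<x<L$.

The complex potential maps each layer conformally onto a strip or a half-plane, so $\nabla\psi$ does not vanish in either closed layer. Let $\rho=\gamma$ in $\Omega_1$ and $\rho=1$ in $\Omega_2$, and define
\[ \sigma:=\rho|\nabla\psi|^2,\qquad U:=\sqrt\rho\,(\psi_y+i\psi_x)=\sqrt\sigma\,e^{i\Theta}.\]
The function $U$ is holomorphic in each layer. We choose its argument $\Theta$ to vanish on the lines $x=0$ and $x=L$. Then $\Theta$ is odd and periodic in $x$, harmonic in each layer, and equal to $\theta$ on both sides of $\Gamma$. It vanishes on the walls, or at infinity. By the maximum principle, $0\le\Theta\le\pi$ in $\Cell$.

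\begin{lemma}\label{Langle}
One has $\dv(\sigma\nabla\Theta)=0$ in each layer. Condition \eqref{Bern} holds for some $R$ if and only if
\begin{equation}\label{weak}
\int\sigma\nabla\Theta\cdot\nabla\varphi=\kappa\int_\Gamma\varphi\sin\theta\,ds
\end{equation}
for all Lipschitz $\varphi$ with compact support in the fluid. For a monotone periodic wave, $0<\theta<\pi$ on $(0,\ell)$.
\end{lemma}

\begin{proof}
The gradients of $\log\sigma$ and $\Theta$ are orthogonal, which gives the first claim. Let $n=iz'$ be the normal pointing into $\Omega_1$. The Cauchy--Riemann equations give
\[ \tfrac12\partial_s(q_2^2-\gamma q_1^2)=(\sigma\partial_n\Theta)_{|\Omega_2}-(\sigma\partial_n\Theta)_{|\Omega_1}.\]
Since $y'=-\sin\theta$, condition \eqref{Bern} says that this jump equals $\kappa\sin\theta$, which is \eqref{weak}. If $\theta$ took the value $0$ or $\pi$ in $(0,\ell)$, Hopf's lemma would make the jump nonzero at a point where $\sin\theta=0$.
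\end{proof}

We use two standard facts about the equation $-\dv(\sigma\nabla v)=f\,ds$, whose source is carried by $\Gamma$. The first is the Schauder estimate for transmission problems (see e.g.\ \cite{XB}).
\begin{itemize}
\item[(T)] Let $\Gamma$ be of class $C^{1,\beta}$, let $\sigma$ be positive and piecewise $C^\beta$, and let $f\in C^\beta(\Gamma)$. Then $H^1$ solutions are piecewise $C^{1,\beta}$. The local estimate depends only on these norms, on $\inf\sigma$, on $\mm$ and on the $L^2$ norm of $v$.
\end{itemize}
The second is Picone's inequality. Suppose that $f\ge0$ on $\Gamma_0$, $f\not\equiv0$, and that $v\in H^1_0(\Cell)$. Then $v>0$ in $\Cell$, and testing with $\varphi^2/v$ gives
\begin{equation}\label{Picone}
\int_{\Gamma_0}\frac fv\,\varphi^2\,ds\le\int_\Cell\sigma|\nabla\varphi|^2\qquad\text{for }\varphi\in H^1_0(\Cell).
\end{equation}
For a wave this applies with $v=\Theta$ and $f=\kappa\sin\theta$.

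\section{A priori estimates}\label{S2}
\subsection{Amplitude and velocity}
The estimates on the amplitude and the velocity do not involve $\mm$. Consider a wave with $\inf_\Gamma y=0$, and let $a:=\max(\psi,0)$ and $b:=\max(-\psi,0)$. These functions are positive exactly in $\Omega_1$ and $\Omega_2$ respectively. The maximum principle gives
\begin{equation}\label{bar}
y-H\le\psi\le y,\qquad\text{and }\ b\le1\ \text{ in case (C).}
\end{equation}
At a trough of a monotone periodic wave, $\psi-y$ attains its maximum. Hence $q_1\le1\le q_2$ there, and
\begin{equation}\label{R}
R\ge1-\gamma .
\end{equation}
Solitary waves satisfy \eqref{R} with equality.

As distributions, $\Delta a=q_1\,ds$ and $\Delta b=q_2\,ds$. Let $z_0\in\Gamma$ and suppose that $B_{2r}(z_0)$ does not meet the walls. Testing with a cutoff function gives
\begin{equation}\label{flux}
\int_{\Gamma\cap B_r(z_0)}q_1\,ds\lesssim\sup_{B_{2r}(z_0)}a,\qquad
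\int_{\Gamma\cap B_r(z_0)}q_2\,ds\lesssim\sup_{B_{2r}(z_0)}b .
\end{equation}
Note that $\Gamma\cap B_r(z_0)$ has length at least $r$.

\begin{proposition}\label{Pamp}
Consider either a wave in case {\rm(C)} that satisfies $\inf_\Gamma y=0$ and \eqref{R}, or a monotone periodic wave in case {\rm(D)}. Then $\kappa H+R\lesssim1$, so that $|Q|\lesssim1$ on $\Gamma$. Moreover,
\[ H\lesssim(1-\gamma)^{-3/2}\ \text{ in case {\rm(C)}},\qquad H\lesssim(1-\gamma)^{-1/2}L\ \text{ in case {\rm(D)}}.\]
\end{proposition}

\begin{proof}
Take $r=\min(H,1)/16$ and a point $z_0\in\Gamma$ of height at most $r$. By \eqref{bar}, and because $H\le\pi$ in case (D), we have $b\lesssim r$ on $B_{2r}(z_0)$. By \eqref{flux}, there is a point of $\Gamma$ of height at most $H/8$ where $q_2\lesssim1$. Since $Q\le q_2^2$, this gives $R-\kappa H/4\lesssim1$.

Next take $z_0$ of height $H/2$ and $r=H/8$. Then $a\le H$ on $B_{2r}(z_0)$, so $q_1\lesssim1$ at a point of height at least $3H/8$. Since $-Q\le q_1^2$, this gives $3\kappa H/4-R\lesssim1$. Adding the two inequalities yields $\kappa H\lesssim1$, and then $R\lesssim1$.

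In case (C), let $Y=A(1-\gamma)^{-1/2}$ with a large absolute constant $A$. We may assume $H\ge Y$. Take $z_0$ of height $Y/2$ and $r=Y/8$. Since $b\le1$, there is a point of height at most $Y$ where $q_2\lesssim1/Y$. For $A$ large, \eqref{Bern} and \eqref{R} give
\[ 1-\gamma-2\kappa Y\le q_2^2\le\tfrac12(1-\gamma).\]
Hence $\kappa\ge(1-\gamma)/(4Y)$, and $H\lesssim1/\kappa\lesssim(1-\gamma)^{-3/2}$.

In case (D), take $z_0\in\Gamma_0$ of height $H/4$ or $3H/4$, and $r=H/16$. The disc $B_{r/2}(z_0)$ contains a subarc of $\Gamma_0$ of length $r/2$. At least $r/(4L)$ periodic translates of this arc lie in $B_r(z_0)$. By \eqref{flux}, $q_1+q_2\lesssim L/H$ at some point of $\Gamma\cap B_r(z_0)$. The affine function $Q$ is therefore $O(L^2/H^2)$ at a height within $H/16$ of $H/4$, and at a height within $H/16$ of $3H/4$. It follows that $1-\gamma\le Q(0)\lesssim L^2/H^2$.
\end{proof}

This proves Theorem~\ref{Tamp} and fixes $C_*$. From now on we assume $\delta\ge8H_*$ and $\ell\ge1$ in case (C).

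\begin{proposition}\label{PLip}
Every monotone periodic wave satisfies $|\nabla\psi|\le\Lambda$, where $\Lambda$ depends only on $\gamma$. If $\mm\ge m>0$, then $\kappa\le C(\gamma,m)$.
\end{proposition}

\begin{proof}
The functions $a$ and $b$ are continuous, nonnegative and subharmonic, and $ab=0$. For $z_0\in\Gamma$, the theorem of Alt, Caffarelli and Friedman \cite{ACF} states that
\[ r\mapsto r^{-4}\int_{B_r(z_0)}|\nabla a|^2\int_{B_r(z_0)}|\nabla b|^2\]
is nondecreasing. Its limit at $r=0$ is $(\pi q_1q_2/2)^2$. Its value at $r=1/4$ is $O((1+H)^4)$, by \eqref{bar} and Caccioppoli's inequality. So both $q_1q_2$ and $|q_2^2-\gamma q_1^2|$ are bounded on $\Gamma$ in terms of $\gamma$, and hence so are $q_1$ and $q_2$. At distance at least $1/4$ from $\Gamma$, the gradient is bounded by \eqref{bar}, interior estimates and reflection in the walls. The maximum principle gives the bound in between.

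Recall that $L\ge m$. Let $\varphi_0$ be a cutoff function equal to $1$ on $[m/3,2m/3]\times[0,H]$ and supported in $(0,m)\times(-1/2,H+1/2)$. The arc $\Gamma_0$ crosses the first rectangle from left to right. So the part of $\Gamma_0$ in that rectangle where $\theta\le\pi/2$ has length at least $m/3$, and
\begin{equation}\label{phi0}
\int_{\Gamma_0}\frac{\sin\theta}{\theta}\,\varphi_0^2\,ds\ge\frac m5 .
\end{equation}
The bound on $\kappa$ now follows from \eqref{Picone}.
\end{proof}

\subsection{Regularity of chord-arc waves}
The next estimate says that a monotone wave can only become singular through the loss of the chord-arc condition. It is proved in Appendix~\ref{App}.

\begin{proposition}\label{Preg}
Let $m\in(0,1)$. There are $\beta\in(0,1)$ and $C>0$, depending on $\gamma$, $\delta$ and $m$ but not on $\ell$, such that every monotone periodic wave with $\mm\ge m$ satisfies
\[ |\theta|_{C^{1,\beta}(\RR)}\le C,\qquad q_1,q_2\ge1/C .\]
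All higher derivatives of $\theta$ are bounded in the same way.
\end{proposition}

\subsection{Waves that do not overhang}
For a graph, the chord-arc constant can only be small if there is a thin spike or if the wave is tall and narrow. We exclude both.

\begin{proposition}\label{Pgraph}
There is $m_0>0$, depending only on $\gamma$, with the following property. Consider a monotone solitary wave with $|\nabla\psi|\le\Lambda$, or a monotone periodic wave in case {\rm(D)}. If it does not overhang, then $\mm\ge m_0$.
\end{proposition}

\begin{proof}
We have $0\le\theta\le\pi/2$ between crest and trough, so $x$ is nondecreasing and $x'+|y'|\ge1$. In case (D) this gives $\pi\le L+H$, so $L$ is bounded below by Proposition~\ref{Pamp}. Set $t_0=\min(1,L)/2$, with $L=\infty$ for a solitary wave.

Suppose that $x(t)\le\varepsilon t$ for some $t\in(0,t_0]$ and $\varepsilon\le1/8$. Then $H-y(t)\ge t/2$. Inside $B_{t/2}(iH)$, the lower fluid is therefore contained in $\{|x|\le\varepsilon t,\ y\le H\}$. This set lies in the downward sector of opening $\pi/2$ with vertex $P=i(H+\varepsilon t)$. So $a$ is positive and harmonic in the part of $B_{t/4}(P)$ that lies in the complementary sector, whose opening is $3\pi/2$. By \eqref{bar}, $a\ge t/8$ on the upper third of the circle $\partial B_{t/4}(P)$. Comparison with the harmonic measure of this arc gives
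\[ t\,\varepsilon^{2/3}\lesssim a(P+i\varepsilon t)\le2\Lambda\varepsilon t .\]
Hence $\varepsilon$ is bounded below in terms of $\gamma$. In other words, $x(t)\ge\varepsilon_0t$ on $[0,t_0]$ for some $\varepsilon_0(\gamma)>0$.

Between $t_0$ and the trough, $x(t)\ge\max(\varepsilon_0t_0,t-H)\ge\varepsilon_1t$ for some $\varepsilon_1(\gamma)>0$. In case (D) the same argument applies at the trough, with $b$ in place of $a$. Thus $x(s')-x(s)\ge\varepsilon_1(s'-s)$ whenever $[s,s']$ contains a crest or a trough. On any other interval, $|z(s')-z(s)|\ge(s'-s)/\sqrt2$.
\end{proof}

\section{Existence results}\label{S3}
\subsection{Periodic waves}

\begin{proposition}\label{Pper}
Let $m\in(0,1)$, and let $\ell\ge1$ in case {\rm(C)} or $\ell=\pi$ in case {\rm(D)}. There is a compact connected subset of $C^1([0,\ell])$ that contains $\theta=0$, whose other elements are monotone periodic waves with $\mm\ge m$, and that contains a wave with $\mm=m$.
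\end{proposition}

\begin{proof}
Let $\KK$ be the cone of nonnegative $\theta\in C^1([0,\ell])$ that vanish at both ends. We extend such a $\theta$ to an odd $2\ell$-periodic function, and associate with it the curve normalized by $x(0)=0$ and $y(\ell)=0$. Let $M$ exceed the $C^1$ bound of Proposition~\ref{Preg}, and set
\[ \OO:=\{\theta\in\KK:\ \max\theta<\pi,\quad \mm>m,\quad |\theta|_{C^1}<M,\quad H<2H_*\}.\]
The last condition is omitted in case (D). The set $\OO$ is bounded and relatively open in $\KK$, and it contains $0$.

For $\theta\in\overline\OO$, solve \eqref{Dir}. The resulting $\sigma$ is piecewise $C^{1/2}$ and bounded below, uniformly on $\overline\OO$. Let $v\in H^1_0(\Cell)$ solve $-\dv(\sigma\nabla v)=\sin\theta\,ds$, and define
\[ \GG(\theta)(s):=v(z(s)).\]
By the maximum principle and (T), applied after odd reflection, $\GG$ maps $\overline\OO$ into a subset of $\KK$ that is bounded in $C^{1,1/2}$. So $\GG$ is compact. It is also continuous, by compactness and the uniqueness of $\psi$ and $v$.

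Suppose that $\theta=\kappa\GG(\theta)$ with $\theta\ne0$ and $\kappa\ge0$. Then $\kappa>0$ and $\theta\in C^{1,1/2}$. In each layer of $\Cell$, the functions $\kappa v$ and $\Theta$ solve $\dv(\sigma\nabla\,\cdot)=0$ with the same boundary values, so they coincide. By Lemma~\ref{Langle}, $\theta$ is a monotone periodic wave.

More generally, let $\theta_1(s):=\sin(\pi s/\ell)$, and suppose that
\begin{equation}\label{homot}
\theta=\kappa\GG(\theta)+t\theta_1,\qquad \theta\in\overline\OO\setminus\{0\},\quad\kappa,t\ge0 .
\end{equation}
Then $\theta\ge\kappa v$ on $\Gamma_0$. By \eqref{Picone} and \eqref{phi0}, $\kappa<K$ for a constant $K$ that is independent of $\theta$ and $t$. In particular, the set
\[ \Sigma:=\{\theta\in\overline\OO:\ \theta=\kappa\GG(\theta)\text{ for some }\kappa\ge0\}\]
is compact.

Let $\OO'\subset\OO$ be any relatively open neighborhood of $0$. We claim that $\Sigma$ meets $\partial\OO'$. Otherwise the fixed point index \cite{Am} of $K\GG$ on $\OO'$ equals $1$, by the homotopy $\kappa\GG$ with $0\le\kappa\le K$. On the other hand, the maps $K\GG+t\theta_1$, $t\ge0$, have no fixed point on $\partial\OO'$, because \eqref{homot} forces $\kappa<K$. For large $t$ they have no fixed point at all. So the index is $0$, a contradiction.

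It follows that the component of $0$ in $\Sigma$ meets $\partial\OO$. If it did not, it would be contained in an open and closed subset of $\Sigma$ that is disjoint from $\partial\OO$, and a small neighborhood of that subset would contradict the claim.

Finally, consider a wave in $\Sigma\cap\partial\OO$. It satisfies $\max\theta<\pi$ by Lemma~\ref{Langle}, and $|\theta|_{C^1}<M$ by Proposition~\ref{Preg}. In case (C) it satisfies $H\le H_*$ by Proposition~\ref{Pamp}. Hence $\mm=m$.
\end{proof}

{\it Proof of Theorem~\ref{Tper}.} Take the union over $m\in(0,1)$ of the sets given by Proposition~\ref{Pper}. They all contain $0$, so the union is connected. The continuous function $\mm$ takes every value in $(0,1]$ on it. Property (iii) is Proposition~\ref{Pgraph}. \qquad\endproof

\subsection{The long wave limit}
We now work in case (C), fix $m\in(0,1)$, and let $\ell\to\infty$. By Section~\ref{S2}, any sequence of horizontal translates of monotone periodic waves with $\mm\ge m$ has a convergent subsequence. The interfaces converge locally in $C^2$, the velocities converge locally up to the interface, and $\kappa$ and $R$ converge. We have to show that the waves do not broaden.

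\begin{lemma}\label{Lflat}
Consider monotone periodic waves with $\mm\ge m$, and parameters $s_n$ such that $s_n\to\infty$ and $\ell_n-s_n\to\infty$. Suppose that the interfaces, translated horizontally by $-x_n(s_n)$, converge to the line $y=Y$. Then $Y=0$, and in the limit $R=1-\gamma$ and $\kappa\le1+\gamma/\delta$.
\end{lemma}

\begin{proof}
Set $p:=1+Y$ and $D:=\delta-Y$. The limiting flow is uniform in each layer, with $q_2=1/p$ and $q_1=\delta/D$. Also $\theta_n\to0$ locally, since the lower fluid lies to the right of the oriented interface and contains the bottom.

By \eqref{axis}, the translated cells exhaust the channel. We may therefore pass to the limit in \eqref{Picone}. Take $\varphi=\varphi_1(\varepsilon x)\varphi_2(y)$, where $\varphi_1$ has compact support and $\varphi_2$ is affine in each layer, equal to $1$ at $y=Y$ and to $0$ on the walls. Letting $\varepsilon\to0$ gives
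\begin{equation}\label{super}
\kappa\le\frac1{p^3}+\frac{\gamma\delta^2}{D^3}.
\end{equation}
Suppose that $Y>0$. By \eqref{Bern} and \eqref{R}, $p^{-2}-\gamma\delta^2D^{-2}\ge1-\gamma-2\kappa Y$, that is,
\[ 2\kappa\ge\frac{p+1}{p^2}+\gamma\,\frac{\delta+D}{D^2}.\]
Combining this with \eqref{super} and dividing by $Y$, we obtain
\[ \frac{p+2}{p^3}\le\gamma\,\frac{2\delta+D}{D^3}.\]
However, $Y\le H_*\le\delta/8$ and $H_*\ge1$, so that $p\le\delta/4$ and $D\ge7\delta/8$. The left side then exceeds $16/\delta^2$, and the right side is less than $5/\delta^2$. Hence $Y=0$. The remaining claims are \eqref{Bern} and \eqref{super}.
\end{proof}

\begin{lemma}\label{Ldecay}
For every $\varepsilon>0$ there is $S>0$ such that every monotone periodic wave with $\mm\ge m$ satisfies $y+\theta\le\varepsilon$ on $[S,\ell]$.
\end{lemma}

\begin{proof}
Suppose that $y_n(t_n)\ge\varepsilon$ for a sequence of waves, with $t_n\le\ell_n$ and $t_n\to\infty$. Divide $[t_n/4,t_n/2]$ into $N_n=\lfloor\sqrt{t_n}\rfloor$ equal intervals. Since $y_n$ is monotone, it varies by at most $H_*/N_n$ on one of them. Centered at the midpoint of that interval, a subsequence of the interfaces converges to a horizontal line of height $Y\ge\varepsilon$. This contradicts Lemma~\ref{Lflat}.

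So $y(S)=\int_S^\ell\sin\theta\,ds$ is uniformly small when $S$ is large. Since $\theta$ is uniformly Lipschitz and $\theta(\ell)=0$, it too is uniformly small on $[S,\ell]$.
\end{proof}

{\it Proof of Theorem~\ref{Tsol}.} Restrict the angles of the waves in Proposition~\ref{Pper} to $[0,\ell]$, and extend them by zero to $[0,\infty)$. By Proposition~\ref{Preg} and Lemma~\ref{Ldecay}, they all lie in a fixed compact set for the uniform norm. Along a sequence $\ell\to\infty$, the connected sets of Proposition~\ref{Pper} therefore converge in Hausdorff distance. The limit $\Sigma_m$ is compact and connected, and it contains $0$.

Let $\theta\in\Sigma_m\setminus\{0\}$. Its odd extension defines a smooth solution of \eqref{Dir}--\eqref{Bern}, with $\kappa\ge0$, $\mm\ge m$ and $|\nabla\psi|\le\Lambda$. By Lemma~\ref{Ldecay}, $y$ and $\theta$ tend to $0$ at infinity, and then $\nabla\psi\to(0,1)$ by compactness. Lemma~\ref{Lflat} with $s_n=\ell_n/2$ gives $\kappa\le1+\gamma/\delta$, that is, $c\ge c_0$. If $\kappa$ were zero, \eqref{weak} and the maximum principle would give $\Theta=0$. So $\theta$ is a monotone solitary wave.

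We check that $\Sigma_m$ contains a wave with $\mm=m$. For each $\ell$, take the periodic wave with $\mm=m$, and choose $s<s'$ with
\[ |z(s')-z(s)|\le(m+1/\ell)(s'-s).\]
Since $\theta$ is uniformly Lipschitz and $m<1$, the difference $s'-s$ stays bounded below as $\ell\to\infty$. Fix $\varepsilon>0$ with $\cos\varepsilon>m$, and let $S$ be given by Lemma~\ref{Ldecay}. Outside the intervals of radius $S$ around the crests we have $x'\ge\cos\varepsilon$. For large $\ell$, the interval $[s,s']$ must therefore meet one of these intervals. Moreover,
\[ x(s')-x(s)\ge(s'-s)\cos\varepsilon-4S\Big(2+\frac{s'-s}{2\ell}\Big),\]
so $s'-s$ stays bounded above. After a shift by a multiple of the period, both $s$ and $s'$ are bounded. The limiting wave then has $\mm=m$.

The union of the sets $\Sigma_m$ over $m\in(0,1)$ satisfies (i) and (ii). Property (iii) follows from Proposition~\ref{Pgraph}. \qquad\endproof

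\section{Links to other models}\label{S4}
\subsection{The strongly nonlinear shallow water model}
Under a rigid lid, the counterpart of the higher order system of \cite{D} is the model of \cite{Mi,CC}. When $\delta>\sqrt\gamma$, this model has solitary waves of elevation of every amplitude less than
\[ H_c:=\frac{\delta-\sqrt\gamma}{1+\sqrt\gamma}.\]
All of them are graphs, and they broaden into a bore as $H\to H_c$. The number $H_c$ is also the only possible height of a bore for the Euler equations.

For $\delta\ge8H_*$ one has $H_c>3H_*$, and the exact waves differ from this picture in three ways. First, by Theorem~\ref{Tamp}, there is no solitary wave of elevation with amplitude in $(H_*,H_c)$, whether overhanging or not. Second, Proposition~\ref{Pamp} applies to bores that lie above their upstream level, so none exists. The first case of the alternative of \cite{AT} is thus excluded. Third, by Theorem~\ref{Tsol}, a connected family of solitary waves leaves the class of graphs, and with it the formulation by Dirichlet-to-Neumann operators used in \cite{BLS,D}.

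This does not conflict with the consistency theorems of those papers. They concern a fixed depth ratio and waves that are long compared with both depths.

\subsection{The free surface, and the limiting wave}
Our results do not cover the free surface of \cite{D}. There, an internal wave displaces the surface and the interface in opposite directions, and the positivity of $\Theta$ is lost. See \cite{CVW} for conjugate flows in that setting.

We have also not identified the limit of the waves as $\mm\to0$. The computations of \cite{GVW,GVWD} indicate a closed bubble of heavy fluid resting on a corner of $120^\circ$. By Proposition~\ref{Preg}, no corner, stagnation point or other singularity can form while $\mm$ stays bounded below.

\appendix
\section{Proof of Proposition~\ref{Preg}}\label{App}
The constants $C$ and $c$ below depend only on $\gamma$, $\delta$ and $m$. By Propositions~\ref{Pamp} and~\ref{PLip}, the quantities $H$, $\kappa$ and $\sigma$ are bounded by $C$, as is $|Q|$ on $\Gamma$.

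\paragraph{Step 1} \emph{An energy inequality.}
The map $s\mapsto z(s)$ is bi-Lipschitz. By a theorem of Tukia \cite{Tu}, it extends to a bi-Lipschitz homeomorphism $F$ of $\CC$, whose constant depends only on $m$. We take $F$ to map the upper half-plane to the side of $\Omega_1$. Fix $r_0$ so small that $F(B_{2r_0}(s))$ stays within distance $1/2$ of $\Gamma$. For $r\le r_0$, set
\[ E(s,r):=\int_{F(B_r(s))}\sigma|\nabla\Theta|^2=\int_{F(B_r(s))}|U'|^2,\qquad A:=B_{2r}(s)\setminus B_r(s).\]
Let $\bar\theta\in[-\pi,\pi]$ be a constant. Test \eqref{weak} with $(\Theta-\bar\theta)\varphi^2$, where $\varphi\circ F$ is a cutoff function equal to $1$ on $B_r(s)$ and supported in $B_{2r}(s)$. Since $|\Theta|\le\pi$, we obtain
\begin{equation}\label{Cacc}
E(s,r)\le\frac C{r^2}\int_{F(A)}\sigma(\Theta-\bar\theta)^2+Cr .
\end{equation}
In particular $E(s,r_0)\le C$.

\paragraph{Step 2} \emph{H\"older continuity of the velocity.}
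Let $d(s):=\dist(s,\ell\mathbb Z)$ and $e:=\int_{F(A)}|U'|^2$. We claim that if $d(s)=0$ or $r\le c\,d(s)$, then $\bar\theta$ can be chosen so that
\begin{equation}\label{Poinc}
\int_{F(A)}\sigma(\Theta-\bar\theta)^2\le Cr^2e .
\end{equation}
Let $A_1$ and $A_2$ be the upper and lower halves of $A$. Let $U_j$ be the restriction of $U$ to $\Omega_j$, and let $\mu_j$ be the mean of $U_j\circ F$ over $A_j$. By Poincar\'e's inequality, $\int_{F(A_j)}|U_j-\mu_j|^2\le Cr^2e$. We look for points $z_j\in\overline{F(A_j)}$ and a number $\bar\theta$ such that
\[ \Theta(z_1)=\Theta(z_2)=\bar\theta,\qquad |U_j(z_j)-\mu_j|^2\le Ce,\qquad|\Theta-\bar\theta|\le\pi\ \text{ on }F(A).\]
Once they are found, the elementary inequality $|U_j|\,|\Theta-\bar\theta|\le\pi|U_j-U_j(z_j)|$ gives \eqref{Poinc}.

If $r\le c\,d(s)$ with $c$ small, then by \eqref{axis} the set $F(B_{2r}(s))$ meets no line of symmetry, so $\Theta$ has a fixed sign on it. The trace inequality on $A_1$ and $A_2$ provides a suitable point $z_1=z_2\in\Gamma$.

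If $d(s)=0$, take $\bar\theta=0$. Choose $z_1$ and $z_2$ on the vertical line through $z(s)$, above and below that point, with $|F^{-1}(z_j)-s|=3r/2$. By \eqref{axis}, they are at distance at least $cr$ from $\Gamma$. The bound on $U_j(z_j)-\mu_j$ then follows from the mean value property. This proves the claim.

Since $e=E(s,2r)-E(s,r)$, inequalities \eqref{Cacc} and \eqref{Poinc} give $E(s,r)\le\lambda E(s,2r)+Cr$ for some $\lambda<1$. This is Widman's hole filling argument. By iteration there is $\beta\in(0,1/2)$ such that
\[ E(s,r)\le C(r/r_1)^{2\beta}\big(E(s,r_1)+r_1\big)\qquad\text{for }r\le r_1,\]
for every radius $r_1\le r_0$ to which the claim applies. At crests and troughs, this gives $E(s,r)\le Cr^{2\beta}$. The same bound follows for any $s$ and $r\ge c\,d(s)$, by inclusion in a disc centered at the nearest crest or trough. For smaller $r$ it follows from the iteration, started at $r_1=\min(r_0,c\,d(s))$.

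The mean value property now gives $|U'(z)|\le C\dist(z,\Gamma)^{\beta-1}$ near $\Gamma$. Integrating this along segments in each half-plane, we find that $U_j\circ F$ is bounded in $C^\beta$ up to the real line. So $U$ is piecewise $C^\beta$ near $\Gamma$, uniformly.

\paragraph{Step 3} \emph{Decay at a point of double stagnation.}
We want to show that $q_1+q_2\ge c$ on $\Gamma$. Suppose not, and take a sequence of waves with points where $q_1+q_2\to0$. Translate these points to the origin and pass to a subsequence along which $F$, $a$, $b$ and $\kappa$ converge.

The limit $\Gamma$ is a bi-Lipschitz image of $\RR$ through $0$. The limits $a$ and $b$ are Lipschitz, harmonic in their layers and zero elsewhere. They are positive in their layers, because the layers are connected and \eqref{bar} passes to the limit. Moreover $Q(y)=-2\kappa y$ with $\kappa\ge0$. Set
\[ u:=\sqrt\gamma\,a-b .\]
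By Step 2, $|u(z)|\le C|z|^{1+\beta}$ near $0$.

Along the sequence, $\Delta u=(\sqrt\gamma\,q_1-q_2)\,ds$ and $|\sqrt\gamma\,q_1-q_2|\le|Q|^{1/2}$. Also, the interface has length at most $2t/m$ in any disc of radius $t$. In the limit, for small $r$ and all $z$ and $t$,
\begin{equation}\label{meas}
|\Delta u|\big(B_t(z)\cap B_r\big)\le C\kappa^{1/2}r^{1/2}\,t .
\end{equation}
If $\kappa=0$, then $u$ is harmonic near $0$, with $\nabla u(0)=0$, and its zero set is a simple arc. This is impossible, so $\kappa>0$.

By \eqref{meas} and Green's formula, $u$ differs in $B_r$ by $O(r^{3/2})$ from the harmonic function with the same boundary values. Let $\omega(r)$ be the distance in $L^\infty(B_r)$ from $u$ to the affine functions. Then
\[ \omega(\tau r)\le C\tau^2\omega(r)+Cr^{3/2}\qquad\text{for }0<\tau\le1/2 .\]
Fixing $\tau$ small and iterating, we find that $u$ is an affine function plus $O(|z|^{3/2})$. The affine function vanishes, since $u=o(|z|)$. Thus
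\begin{equation}\label{32}
\mathsf A(r):=\sup_{B_r}a\le Cr^{3/2},\qquad\mathsf B(r):=\sup_{B_r}b\le Cr^{3/2}.
\end{equation}

\paragraph{Step 4} \emph{There is no such point.}
Let $\chi$ be the indicator function of $\Omega_2$. For a wave, integration by parts in each layer and \eqref{Bern} give
\begin{equation}\label{inner}
\int|\nabla u|^2\dv\xi-2\nabla u\cdot(D\xi\,\nabla u)+\chi\dv(Q\xi)=0
\end{equation}
for every smooth vector field $\xi$ supported near $0$. This identity passes to the limit of Step 3 by dominated convergence. With radial fields $\xi$ it gives, for almost every small $r$,
\[ 3\int_{B_r}Q\chi=r\int_{\partial B_r}\big(|\nabla u|^2+Q\chi-2u_r^2\big).\]
We also have $\int_{B_r}|\nabla u|^2=\int_{\partial B_r}uu_r$, because $u=0$ on $\Gamma$. As in \cite{VW}, it follows that
\[ W(r):=r^{-3}\int_{B_r}\big(|\nabla u|^2+Q\chi\big)-\tfrac32r^{-4}\int_{\partial B_r}u^2\]
satisfies
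\[ W'(r)=2r^{-5}\int_{\partial B_r}\big(z\cdot\nabla u-\tfrac32u\big)^2 .\]
By \eqref{32}, $W$ is bounded below, so $W'$ is integrable near $0$.

Take any sequence $r_k\to0$. By \eqref{meas} and \eqref{32}, the functions $u_k:=r_k^{-3/2}u(r_k\,\cdot)$ are locally equicontinuous and locally bounded in $H^1$. Along a subsequence they converge to a function $u_\infty$, and the curves $\Gamma/r_k$ converge to a bi-Lipschitz image $\Gamma_\infty$ of $\RR$. Since $W'$ is integrable, $u_\infty$ is homogeneous of degree $3/2$. It is harmonic off $\Gamma_\infty$, vanishes on $\Gamma_\infty$, and has one sign on each side.

If $u_\infty\not\equiv0$, it is nonzero everywhere on one side of $\Gamma_\infty$. By homogeneity that side is a sector of opening $2\pi/3$, and the other side has opening $4\pi/3$.

If $u_\infty\equiv0$, then $\nabla u_k\to0$ in $L^2_{\rm loc}$ by Caccioppoli's inequality. Rescaling \eqref{inner} and using $\kappa>0$, we get $\int\chi_\infty\dv(y\xi)=0$ for all $\xi$. So $\chi_\infty$ is constant on $\{y>0\}$ and on $\{y<0\}$, and $\Gamma_\infty$ is the horizontal axis.

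In both cases the two sides of $\Gamma_\infty$ are sectors, and their openings satisfy
\[ \frac\pi{\omega_1}+\frac\pi{\omega_2}\le\frac94 .\]

The two sides of $\Gamma$ are non-tangentially accessible domains. In such a domain, a positive harmonic function that vanishes on the boundary has the doubling property, here $\mathsf A(2r)\le C\mathsf A(r)$, and satisfies scale invariant H\"older estimates \cite{JK}. Along a further subsequence, $a(r_k\,\cdot)/\mathsf A(r_k)$ therefore converges to a positive harmonic function in the first sector that vanishes on its boundary. Such a function is homogeneous of degree $\pi/\omega_1$. Hence $\mathsf A(r_k/2)/\mathsf A(r_k)\to2^{-\pi/\omega_1}$, and likewise $\mathsf B(r_k/2)/\mathsf B(r_k)\to2^{-\pi/\omega_2}$. Since the sequence $r_k$ was arbitrary,
\[ \liminf_{r\to0}\frac{\mathsf A(r/2)\,\mathsf B(r/2)}{\mathsf A(r)\,\mathsf B(r)}\ge2^{-9/4}.\]
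This implies that $r^{-5/2}\mathsf A(r)\mathsf B(r)$ is bounded below as $r\to0$, which contradicts \eqref{32}. So $q_1+q_2\ge c$ on $\Gamma$.

\paragraph{Step 5} \emph{Conclusion.}
Near each point of $\Gamma$, at least one of $U_1$ and $U_2$ is bounded away from zero. Its argument on $\Gamma$ is $\theta$. By Step 2, $\theta$ is therefore bounded in $C^\beta$, and $\Gamma$ is uniformly of class $C^{1,\beta}$.

Suppose that $q_1$ or $q_2$ could be arbitrarily small. The limiting procedure of Step 3 would then produce a positive harmonic function in a $C^{1,\beta}$ domain that vanishes on the boundary and has zero gradient at a boundary point. Hopf's lemma, which holds in such domains, excludes this. So $q_1,q_2\ge c$.

Near $\Gamma$, the coefficient $\sigma$ is now bounded below and piecewise $C^\beta$. Applying (T) to \eqref{weak} bounds $\theta$ in $C^{1,\beta}$. This improves the regularity of $\Gamma$ and of $\sigma$ by one derivative, and the higher bounds follow by induction. \qquad\endproof

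\end{document}
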